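\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\sL}{\mathscr L}
\newcommand{\Ls}{\mathscr L^*}
\newcommand{\Tor}{\mathbb T^d_{\mathscr L}}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cC}{\mathcal C}
\newcommand{\im}{\mathrm i}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\rI}{\mathrm{I}}
\newcommand{\rII}{\mathrm{II}}

\title{Optimal growth of Sobolev norms on flat tori\\ for potentials of finite regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
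\maketitle

\begin{abstract}
We study the linear Schr\"odinger equation on an arbitrary flat torus of dimension $d$, with a real potential having $a$ bounded derivatives in time and $b$ in space. For $b\ge 2a>2$ we prove that the $H^r$ norms grow at most as $t^{\gamma r}$, where $\gamma=\frac{1-\theta}{2-\theta}$ and $\theta=(1-\frac1a)(1-\frac1b)^{d-1}$, and that this rate is attained on every flat torus. For $a=b>2$ and $d\ge57$ we show that the reciprocal of the best exponent lies between $\frac b{d+1}+1$ and $\frac b{d+1}+2$.

The proofs reduce the dynamics to a shortest path problem in the dual lattice. The upper bound comes from a modified energy built from the resonant sublattices, and the lower bounds from exact solutions which follow a prescribed path.
\end{abstract}

\section{Introduction}

A time dependent potential can pump energy into a quantum particle, and the Sobolev norms of the wave function measure how fast it does so. On tori this process is slow: if all the derivatives of the potential are bounded, the norms are $O(t^\epsilon)$ for every $\epsilon>0$. This was proved by Bourgain \cite{Bou99b} on the standard torus, put in an abstract form by Delort \cite{Del10}, and extended to every flat torus by Berti and Maspero \cite[Theorem 1.1]{BM19}. In this paper we find the exact rate of growth for classes of potentials with finitely many bounded derivatives.

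Let $\sL$ be a lattice of $\R^d$, let $\Tor:=\R^d/\sL$, and let
$$
\Ls:=\{\xi\in\R^d\colon \xi\cdot x\in2\pi\Z\ \ \forall x\in\sL\}
$$
be the dual lattice. The function $e^{\im\xi\cdot x}$, $\xi\in\Ls$, is an eigenfunction of $-\Delta$ with eigenvalue $|\xi|^2$, which we call the \emph{energy} of $\xi$. We consider
\begin{equation}\label{sch}
\im\partial_t\psi=-\Delta\psi+V(t,x)\psi\,,\qquad x\in\Tor\,,\qquad \psi(0)=\psi_0\,,
\end{equation}
where $V$ belongs to the space $\cC^{a,b}$ of real functions with
$$
|V|_{a,b}:=\sup_x\|V(\cdot,x)\|_{C^a(\R)}+\sup_t\|V(t,\cdot)\|_{C^b(\Tor)}<\infty\,.
$$
Here $a,b>0$ are real numbers, and $C^a$, $C^b$ carry the usual H\"older norms (for an integer exponent, the supremum of the derivatives up to that order).

All our results come from one problem on the lattice. A \emph{path} is a sequence of points of $\Ls$. We give to a step from $\xi$ to $\xi'$ the \emph{cost}
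\begin{equation}\label{cost}
\fc(\xi,\xi'):=\big||\xi'|^2-|\xi|^2\big|^a+|\xi'-\xi|^b\,,
\end{equation}
and to a path the sum of the costs of its steps. A potential in $\cC^{a,b}$ can drive a solution along any path in a time proportional to its cost, see Proposition \ref{prop:follow}. Conversely, a weight which varies slowly with respect to the cost is almost conserved by every solution, see Proposition \ref{prop:prop}. So we have to find the cheapest way of going far from the origin. The cluster decompositions of \cite{Bou99b,BM19} show that some step must be expensive. With finite regularity one also needs to know how often steps of each size must occur, and it turns out that $d$ different scales contribute equally to the total.

\subsection{The optimal rate of growth}

For $\psi=\sum_{\xi}\psi_\xi e^{\im\xi\cdot x}$ we write $\|\psi\|_r^2:=\sum_\xi\langle\xi\rangle^{2r}|\psi_\xi|^2$, with $\langle\xi\rangle:=\sqrt{1+|\xi|^2}$, for the norm of $H^r$. For $a,b>1$ we set
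\begin{equation}\label{gamma}
\gamma=\gamma(a,b):=\frac{1-\theta}{2-\theta}\,,\qquad
\theta:=\Big(1-\frac1a\Big)\Big(1-\frac1b\Big)^{d-1}.
\end{equation}

\begin{theorem}[Upper bound]\label{thm:up}
Let $a>1$, $b\ge2a$ and $0<r<b$. On any flat torus, for any $V\in\cC^{a,b}$ and $\psi_0\in H^r$, the solution of \eqref{sch} satisfies
\begin{equation}\label{growth}
\|\psi(t)\|_r\le C\big(\|\psi_0\|_r+\langle t\rangle^{\gamma r}\|\psi_0\|_0\big)\,,\qquad\forall t\in\R\,,
\end{equation}
where $C$ depends only on $\sL,a,b,r$ and $|V|_{a,b}$.
\end{theorem}

\begin{theorem}[Optimality]\label{thm:low}
Let $a>1$ and $b>a+1$ (in particular, any $b\ge2a$), and let $\delta>0$. On any flat torus there is a smooth real potential with $|V|_{a,b}\le\delta$ such that the solution of \eqref{sch} with $\psi_0=1$ is smooth and, for some constants $c_r>0$,
$$
\|\psi(t)\|_r\ge c_r\,t^{\gamma r}\,,\qquad\forall t\ge0\,,\ \ \forall r>0\,.
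$$
\end{theorem}

The two bounds agree up to a multiplicative constant, and the rate does not depend on the lattice. The range $b\ge2a$ contains the parabolic H\"older spaces $\cC^{b/2,b}$, in which, as in the equation, one time derivative counts as two space derivatives. Since $1-\theta\le\frac1a+\frac{d-1}b$, we have
\begin{equation}\label{gamma2}
\frac1{\gamma(a,b)}=1+\frac1{1-\theta}\ \ge\ 1+\Big(\frac1a+\frac{d-1}b\Big)^{-1}.
\end{equation}
Letting $a,b\to\infty$ we recover the $\langle t\rangle^\epsilon$ bound of \cite{BM19}.

That bound has been extended to unbounded perturbations by Bambusi--Langella--Montalto \cite{BLM22}, and to other integrable systems by Bambusi--Langella \cite{BL22}. These papers assume $C^\infty$ regularity. For more regular potentials slower rates are known: powers of $\log t$ in analytic and Gevrey classes, see Bourgain \cite{Bou99a}, Wang \cite{Wan08}, Fang--Zhang \cite{FZ12} and Maspero--Robert \cite{MR17}, and intermediate rates in Denjoy--Carleman classes, see Wu--Xue \cite{WX26}. The adiabatic methods of Nenciu \cite{Nen97} and Barbaroux--Joye \cite{BJ98} need increasing spectral gaps, which flat tori have only for $d=1$. To our knowledge the optimal exponent for potentials of finite regularity had not been determined.

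Growing solutions of \eqref{sch} were constructed by Bourgain \cite{Bou99a} on the circle and by Chabert \cite{Cha25} on the two dimensional torus, with logarithmic rates. Like \cite{Cha25}, we move the solution through a sequence of resonant transfers.

\subsection{Potentials with the same regularity in time and space}

It is natural to ask whether \eqref{growth} holds without the assumption $b\ge2a$. For $a=b$ large this would give an exponent close to $d/b$, as the Nekhoroshev estimates for finitely differentiable convex Hamiltonians suggest (cf.\ \cite{Bn10}). Theorem \ref{thm:up} gives only $\gamma(b/2,b)$, which is close to $(d+1)/b$. In high dimension the second value is the correct one.

\begin{theorem}[The case $a=b$]\label{thm:iso}
Let $d\ge57$, $b>2$ and $\delta>0$. On any flat torus there are a smooth real potential with $\|V\|_{C^b(\R\times\Tor)}\le\delta$ and times $t_n\to\infty$ such that the solution of \eqref{sch} with $\psi_0=1$ is smooth and, for some $c_r>0$,
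$$
\|\psi(t_n)\|_r\ge c_r\,t_n^{\frac{d+1}{b+2d+2}\,r}\,,\qquad\forall n\,,\ \ \forall r>0\,.
$$
\end{theorem}

Fix $r\in(0,b)$ and let $\gamma_b$ be the infimum of the exponents $\gamma$ for which \eqref{growth} holds for all $V\in\cC^{b,b}$. By Theorems \ref{thm:up}, \ref{thm:iso} and \eqref{gamma2},
$$
\frac b{d+1}+1\le\frac1{\gamma_b}\le\frac b{d+1}+2\qquad\text{if } d\ge57\,.
$$
Moreover the assumption $b\ge2a$ of Theorem \ref{thm:up} cannot be replaced by $b\ge\vartheta a$ with $1\le\vartheta<2$. Indeed $\cC^{b,b}\subset\cC^{b/\vartheta,b}$, and \eqref{gamma2} gives $\gamma(b/\vartheta,b)<\gamma_b$ for $d\ge57$ and $b$ large.

We do not determine the exact exponent when $b<2a$. For $d<57$, Theorems \ref{thm:up} and \ref{thm:low} give $\gamma(b,b+2)\le\gamma_b\le\gamma(b/2,b)$, which places $b\gamma_b$ between $d-o(1)$ and $d+1$ as $b\to\infty$. The number $57$ has not been optimized.

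\medskip
\noindent{\bf Notation.} We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The constants may depend on $\sL,a,b,r,|V|_{a,b}$, but not on the large parameters $\lambda,M,N,T,K,L$ used below.

\section{Growth of Sobolev norms: the upper bound}\label{sec:up}

For $a,b>1$ and a parameter $\lambda\ge1$ we define the nondecreasing sequences of scales
\begin{equation}\label{scales}
M_1:=\lambda^{\frac a{a-1}},\qquad M_{m+1}:=M_m^{\frac b{b-1}},\qquad N_m:=M_m/\lambda\,,\qquad K_m:=M_m^{1/b},
\end{equation}
and we put $N:=N_d$, $T:=\lambda N^2$. Then $M_d=\lambda^{1/\theta}$ and
\begin{equation}\label{scales2}
N_1=M_1^{1/a}=\lambda^{\frac1{a-1}},\qquad N_{m+1}=K_{m+1}N_m\,,\qquad N=T^\gamma.
\end{equation}
We measure the variation of a function $f\colon\Ls\to\R$ by
$$
\osc_Mf:=\sup\big\{|f(\xi)-f(\xi')|\colon\fc(\xi,\xi')\le M\big\}\,,\qquad
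[f]:=\sum_{M=1,2,4,\dots}\frac{\osc_Mf}M\,.
$$
Theorem \ref{thm:up} is the combination of a geometric and an analytic statement.

\begin{proposition}[Modified energy]\label{prop:F}
Let $a>1$ and $b\ge2a$. For any $\lambda\ge1$ there is $F\colon\Ls\to\R$ such that $0\le F(\xi)-|\xi|^2\lesssim N^2$ and $[F]\lesssim1/\lambda$.
\end{proposition}

\begin{proposition}[Slowly varying weights]\label{prop:prop}
Let $a,b>0$, $0<r<b$ and $V\in\cC^{a,b}$. Let $N\ge1$ and $1\le T\le N^b$ be arbitrary, and let $w\colon\Ls\to(0,\infty)$ satisfy
$$
w(\xi)\asymp(N+|\xi|)^r,\qquad[\log w]\lesssim1/T\,.
$$
Then, with $w$ acting as a Fourier multiplier, $\|w\psi(t)\|_0\lesssim\|w\psi_0\|_0$ for all $\psi_0\in H^r$ and $|t|\le T$.
\end{proposition}

They are proved in Sections \ref{sec:F} and \ref{sec:prop}. Let us first deduce the theorem.

\paragraph{Proof of Theorem \ref{thm:up}.}
Given $t$, choose $\lambda\ge1$ such that $T=\langle t\rangle$. By \eqref{scales2}, $T=N_1^{a-1}N^2\le N^{a+1}\le N^b$. The weight $w:=(N^2+F)^{r/2}$ satisfies $w\asymp(N+|\xi|)^r$ and $[\log w]\lesssim[F]/N^2\lesssim1/T$. Hence
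$$
\|\psi(t)\|_r\lesssim\|w\psi(t)\|_0\lesssim\|w\psi_0\|_0\lesssim\|\psi_0\|_r+N^r\|\psi_0\|_0\,,
$$
and $N=\langle t\rangle^\gamma$. \hfill$\Box$

\subsection{Proof of Proposition \ref{prop:F}}\label{sec:F}

Call a sublattice $\Lambda\subset\Ls$ of rank $m\in\{1,\dots,d\}$ \emph{admissible} if it has a basis $k_1,\dots,k_m$ with $|k_i|\le K_i$. Its covolume $|\Lambda|:=|k_1\wedge\dots\wedge k_m|$ satisfies
\begin{equation}\label{covol}
1\lesssim|\Lambda|\le K_2\cdots K_{m+1}=N_{m+1}/N_1\,.
\end{equation}
The lower bound holds because $k_1\wedge\dots\wedge k_m$ is a nonzero point of the fixed lattice $\bigwedge^m\Ls$, as in \cite[Lemma 2.7]{BM19}. We set
$$
\rho_\Lambda:=4^mN_m/|\Lambda|\lesssim N_m\,.
$$
The lattice $\{0\}$ is also admissible, with $m=0$, $|\{0\}|:=1$ and $\rho_{\{0\}}:=0$. Let $P_\Lambda$ be the orthogonal projector on the span of $\Lambda$, and define
$$
F(\xi):=\max_{\Lambda\ \rm admissible}F_\Lambda(\xi)\,,\qquad F_\Lambda(\xi):=|\xi|^2-|P_\Lambda\xi|^2+\rho_\Lambda^2\,.
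$$
The choice of widths $\rho_\Lambda$ inversely proportional to the covolume comes from P\"oschel's geometry of resonances \cite{Pos93}; resonant blocks of Nekhoroshev type were used for \eqref{sch} in \cite{BLM22}. Clearly $0\le F(\xi)-|\xi|^2\lesssim N^2$.

Let $M\ge1$ and $\fc(\xi,\xi')\le M$, with $F(\xi)\ge F(\xi')$. Put $k:=\xi'-\xi$ and $\omega:=|\xi'|^2-|\xi|^2$. Since $b\ge2a$,
\begin{equation}\label{recoil}
2|\xi\cdot k|\le|\omega|+|k|^2\le2M^{1/a}.
\end{equation}
Let $\Lambda$, of rank $m$, realize the maximum at $\xi$. Comparing with $\{0\}$ we find $|P_\Lambda\xi|\le\rho_\Lambda$. Therefore
\begin{equation}\label{diffF}
F(\xi)-F(\xi')\le F_\Lambda(\xi)-F_\Lambda(\xi')=-\omega+2P_\Lambda\xi\cdot k+|P_\Lambda k|^2\le2M^{1/a}+2\rho_\Lambda|k|\,.
\end{equation}
If $k$ lies in the span of $\Lambda$, then $F_\Lambda(\xi)=F_\Lambda(\xi')$, and so $F(\xi)=F(\xi')$. Otherwise $m<d$, and there are two cases.
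\\[1mm]
{\em Case 1:} $|k|>K_{m+1}$. Then $M\ge M_{m+1}$. The right hand side of \eqref{diffF} is $O(M^{1/a}+N_mM^{1/b})$, and the second term is absent if $m=0$.
\\[1mm]
{\em Case 2:} $|k|\le K_{m+1}$. Then $\Lambda':=\Lambda+\Z k$ is admissible, and $|\Lambda'|=|\Lambda|\,|k^\perp|$, where $k^\perp:=k-P_\Lambda k$. By \eqref{scales2} and \eqref{covol},
$$
R:=\rho_{\Lambda'}|k^\perp|=4^{m+1}N_{m+1}/|\Lambda|\ge4N_1\,,\qquad\rho_\Lambda|k|\le R/4\,.
$$
The inequality $F_{\Lambda'}(\xi)\le F_\Lambda(\xi)$ gives
$$
(\xi\cdot k^\perp)^2\ge|k^\perp|^2(\rho_{\Lambda'}^2-\rho_\Lambda^2)\ge\tfrac{15}{16}R^2.
$$
Hence $|\xi\cdot k|\ge|\xi\cdot k^\perp|-\rho_\Lambda|k|\ge R/2$, and $R\le2M^{1/a}$ by \eqref{recoil}. It follows that $M\ge N_1^a=M_1$, and that the right hand side of \eqref{diffF} is at most $3M^{1/a}$.

\smallskip
Altogether
$$
\osc_MF\lesssim M^{1/a}\,{\bf 1}_{M\ge M_1}+\sum_{m=1}^{d-1}N_mM^{1/b}\,{\bf 1}_{M\ge M_{m+1}}\,.
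$$
Summing the geometric series and using \eqref{scales}, we conclude that
$$
[F]\lesssim M_1^{\frac1a-1}+\sum_{m=1}^{d-1}N_mM_{m+1}^{\frac1b-1}=\frac d\lambda\,.\eqno\Box
$$

\subsection{Proof of Proposition \ref{prop:prop}}\label{sec:prop}

As in Bourgain \cite{Bou99b}, we work with space-time frequencies $\zeta=(\tau,\xi)\in\R\times\Ls$, corresponding to the waves $e^{\im(\xi\cdot x-\tau t)}$. Functions of $\zeta$ act as Fourier multipliers on $L^2(\R\times\Tor)$. We write $\|\cdot\|$ for the norm of this space and for the operator norm. Put
$$
\fc(\zeta):=|\tau|^a+|\xi|^b,\qquad\Phi(\xi):=(|\xi|^2,\xi)\,,\qquad D(\zeta):=\min_{\xi'\in\Ls}\fc\big(\zeta-\Phi(\xi')\big)\,.
$$
Thus $\fc(\xi,\xi')=\fc(\Phi(\xi)-\Phi(\xi'))$, and $\fc(\zeta+\zeta')\le Q(\fc(\zeta)+\fc(\zeta'))$ with $Q:=2^{\max(a,b)}$.

For $M\ge1$, let $V_M$ be the convolution of $V$ in $t$ and in $x$, at the scales $M^{-1/a}$ and $M^{-1/b}$, with fixed real Schwartz kernels whose Fourier transforms have small support and equal $1$ near the origin. The spectrum of $V_M$, i.e.\ the support of its Fourier transform, is a compact subset of $\{\fc<M\}$. Moreover $\|V-V_M\|_{L^\infty}\lesssim1/M$ by Taylor's formula.

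\begin{lemma}\label{lem:bern}
Let the spectrum of $g\in L^\infty(\R\times\Tor)$ be a compact subset of $\{\fc<M\}$. Let $Z\subset\R\times\Ls$ and $W(\zeta)>0$ be measurable, and assume that $|\log W(\zeta)-\log W(\zeta')|\le\eta$ whenever $\zeta,\zeta'\in Z$ and $\fc(\zeta-\zeta')<M$. Then
$$
\|{\bf 1}_Z(WgW^{-1}-g){\bf 1}_Z\|\le(e^\eta-1)\|g\|_{L^\infty}\,.
$$
\end{lemma}

\begin{proof}
Take unit vectors $u,v$ whose Fourier transforms vanish outside a subset of $Z$ on which $\log W$ is bounded. The entire function $f(y):=\langle W^{\im y}gW^{-\im y}u,v\rangle$ is bounded by $\|g\|_{L^\infty}$ on $\R$. If $\log W$ takes its values in $\epsilon\Z$, then $f$ is a trigonometric polynomial with frequencies in $[-\eta,\eta]$. Bernstein's inequality gives $|f^{(n)}(0)|\le\eta^n\|g\|_{L^\infty}$, and therefore $|f(-\im)-f(0)|\le(e^\eta-1)\|g\|_{L^\infty}$. In general we round $\log W$ to $\epsilon\Z$, which replaces $\eta$ by $\eta+\epsilon$, and let $\epsilon\to0$.
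\end{proof}

With $W=(N+|\xi|)^r$ the lemma gives $\|w(V_{2M}-V_M)w^{-1}\|\lesssim M^{-1}(1+M^{1/b}/N)^r$ and $\|wV_1w^{-1}\|\lesssim1$. Since $r<b$, a dyadic summation yields
\begin{equation}\label{tail}
\|wVw^{-1}\|\lesssim1\,,\qquad\|w(V-V_M)w^{-1}\|\lesssim1/M\quad\text{for }1\le M\le N^b.
\end{equation}
The first operator acts at each time separately, so $wV(t,\cdot)w^{-1}$ is bounded on $L^2(\Tor)$ uniformly in $t$. By Duhamel's formula \eqref{sch} is well posed in $H^r$, and
\begin{equation}\label{local}
Y(t):=\|w\psi(t)\|_0\quad\text{satisfies}\quad Y(t)\asymp Y(s)\ \text{ for }|t-s|\le1\,.
\end{equation}
Fix a nonzero real $\chi\in C_c^\infty(-1,1)$. For $s\in\R$ and $n\ge0$ put $u_n(t,x):=\chi^{(n)}(t-s)\psi(t,x)$. Then
\begin{equation}\label{un}
\sigma u_n=Vu_n+\im u_{n+1}\,,\qquad\sigma(\zeta):=\tau-|\xi|^2.
\end{equation}
The next lemma says that the solution is concentrated near the discrete paraboloid $\Phi(\Ls)$.

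\begin{lemma}\label{lem:ell}
For $1\le M\le N^b$ we have $\|w{\bf 1}_{D>M}u_0\|\lesssim Y(s)/M$.
\end{lemma}

\begin{proof}
Let $E_n(M):=\|w{\bf 1}_{D>M}u_n\|$. By \eqref{local}, $E_n(M)\le C_nY(s)$. Suppose that $M':=M/(2Q)\ge1$. Then ${\bf 1}_{D>M}V_{M'}{\bf 1}_{D\le M'}=0$. Since $D\le|\sigma|^a$, \eqref{un} and \eqref{tail} give
$$
M^{1/a}E_n(M)\le C_n\big(E_n(M')+Y(s)/M\big)+E_{n+1}(M)\,.
$$
Hence, if $E_n(M)\le C_nM^{-\beta}Y(s)$ for all $n$ and $M$, with some $\beta\in[0,1]$, the same holds with $\beta+1/a$ in place of $\beta$ and new constants. Starting from $\beta=0$ we reach $\beta\ge1$ in finitely many steps.
\end{proof}

We now extend $w$ away from the paraboloid. Let $\pi(\zeta)$ be the first point, in a fixed enumeration of $\Ls$, which realizes the minimum defining $D(\zeta)$. Put
$$
W(\zeta):=w(\pi(\zeta))\ \text{ if }D(\zeta)\le T\,,\qquad W(\zeta):=w(\xi)\ \text{ otherwise}\,.
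$$
In the first case $|\pi(\zeta)-\xi|\le T^{1/b}\le N$. Thus $W(\zeta)\asymp w(\xi)$ everywhere, and $z:=Wu_0$ satisfies $\|z\|\asymp Y(s)$. Write $\mathcal K(g):=WgW^{-1}-g$. Since $\partial_su_0=-u_1$, and $\sigma$ and $V$ are real, \eqref{un} gives
\begin{equation}\label{der}
\frac d{ds}\|z\|^2=2\,{\rm Im}\,\langle\mathcal K(V)z,z\rangle\,.
\end{equation}
Note that $\sigma z\in L^2$, again by \eqref{un}.

For dyadic $M\le T$ put $z_M:={\bf 1}_{D\le M}z$ and $B_M:=\langle\mathcal K(V_M)z_M,z_M\rangle$. Fix a power of two $Q'\ge3Q^2$. If $D(\zeta),D(\zeta')\le M$ and $\fc(\zeta-\zeta')<M$, then $\fc(\pi(\zeta),\pi(\zeta'))\le Q'M$. So Lemma \ref{lem:bern} applies with $Z=\{D\le M\}$ and
$$
\eta=\eta_M:=\osc_{Q'M}\log w\lesssim M/T\le1\,.
$$
In particular $|B_1|\lesssim\eta_1Y(s)^2$. For $M\ge2$,
\begin{align*}
B_M-B_{M/2}={}&\langle\mathcal K(V_M-V_{M/2})z_M,z_M\rangle+\langle\mathcal K(V_{M/2})(z_M-z_{M/2}),z_M\rangle\\
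&+\langle\mathcal K(V_{M/2})z_{M/2},z_M-z_{M/2}\rangle\,,
\end{align*}
and each term is $O(\eta_MM^{-1}Y(s)^2)$ by Lemmas \ref{lem:bern} and \ref{lem:ell}. Finally, for the largest dyadic $M\le T$, \eqref{tail} and Lemma \ref{lem:ell} give $|\langle\mathcal K(V)z,z\rangle-B_M|\lesssim Y(s)^2/T$. Adding these bounds,
$$
|\langle\mathcal K(V)z,z\rangle|\lesssim\big([\log w]+T^{-1}\big)Y(s)^2\lesssim T^{-1}\|z\|^2.
$$
By \eqref{der} and Gronwall's lemma, $Y(s)\lesssim Y(0)$ for $|s|\le T$. \hfill$\Box$

\section{Solutions with the optimal rate of growth}\label{sec:low}

Both lower bounds use the following statement.

\begin{proposition}[Following a path]\label{prop:follow}
Let $a,b,\delta>0$ and let $(\xi_n)_{n\ge0}$ be a path in $\Ls$ with $\xi_{n+1}\ne\xi_n$. There are a constant $C_\delta>0$, a smooth real potential with $|V|_{a,b}\le\delta$ and a smooth solution of \eqref{sch} such that
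$$
\psi(t_n)=c_ne^{\im\xi_n\cdot x},\quad|c_n|=c_0=1\,,\qquad\text{at the times}\quad t_n:=C_\delta\sum_{i<n}\fc(\xi_i,\xi_{i+1})\,.
$$
For $t_n\le t\le t_{n+1}$ and $r>0$ one has $\|\psi(t)\|_r\ge\frac12\min(\langle\xi_n\rangle,\langle\xi_{n+1}\rangle)^r$. If $a=b$ one can also require $\|V\|_{C^b(\R\times\Tor)}\le\delta$.
\end{proposition}

Fix a basis $v_1,\dots,v_d$ of $\Ls$. Let $f_1,\dots,f_d$ be its Gram--Schmidt orthonormalization, and let $\Ls_m:=\Z v_1+\dots+\Z v_m$. With the scales \eqref{scales}, consider the boxes
$$
\mathcal R_A:=\{\xi\in\R^d\colon A^{-1}N_i\le\xi\cdot f_i\le AN_i\,,\ \ i=1,\dots,d\}\,.
$$

\begin{proposition}[Cheap paths]\label{prop:cheap}
Let $a>1$, $b>a+1$ and $1\le m\le d$. For any $A\ge1$ there is $A'$ such that, for all large $\lambda$, any two lattice points $\xi,\xi'\in\mathcal R_A$ with $\xi-\xi'\in\Ls_m$ are joined by a path in $\mathcal R_{A'}$ of cost at most $A'M_m|\xi-\xi'|$.
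\end{proposition}

\paragraph{Proof of Theorem \ref{thm:low}.}
Let $\lambda_n:=2^n\lambda_0$ with $\lambda_0$ large, and let $\xi^{(n)}$ be a lattice point nearest to $\sum_iN_i(\lambda_n)f_i$. For a fixed $A$ and $\lambda=\lambda_n$, both $\xi^{(n)}$ and $\xi^{(n+1)}$ lie in $\mathcal R_A$. By Proposition \ref{prop:cheap} they are joined by a path of cost $O(M_dN_d)=O(T(\lambda_n))$, on which $|\xi|\gtrsim N(\lambda_n)$. We concatenate these paths, add a first step from $0$ to $\xi^{(0)}$, and apply Proposition \ref{prop:follow}. During the $n$-th path we have $t\lesssim C_\delta T(\lambda_n)$, while $\|\psi(t)\|_r\gtrsim N(\lambda_n)^r=T(\lambda_n)^{\gamma r}$. During the first step $\|\psi(t)\|_r\ge1$. \hfill$\Box$

\begin{remark}
The case $a<1<b$, $b\ge2a$, needs no lattice geometry. Theorems \ref{thm:up} and \ref{thm:low} hold there with $1/\gamma=1+a(b-1)/(b-a)$. Indeed, let $K:=N^{a/(b-a)}\le N$ and $T:=NK^{b-1}$. The weight $w=(N^2+|\xi|^2)^{r/2}$ satisfies $\osc_M\log w\lesssim\min(M^{1/a}N^{-2},M^{1/b}N^{-1})$, so $[\log w]\lesssim1/T$. On the other hand, steps of length $\asymp K$ along $\N v_1$ lead from $|\xi|\approx N$ to $|\xi|\approx2N$ at cost $O(T)$.
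\end{remark}

\subsection{Proof of Proposition \ref{prop:follow}}

Consider one step from $\xi$ to $\xi'=\xi+k$. Put $\bar\xi:=\xi+k/2$ and $\omega:=2\bar\xi\cdot k=|\xi'|^2-|\xi|^2$, and let
$$
\alpha:=\delta'/\fc(\xi,\xi')\,,\qquad\epsilon:=\alpha/|k|^2,
$$
where $\delta'>0$ is small. Since $|k|\gtrsim1$, both numbers are $O(\delta')$. With the functions $z,q$ of Lemma \ref{lem:pulse}, set
$$
\psi:=e^{\im\bar\xi\cdot x-\im(|\bar\xi|^2+|k|^2/4)t}\,z(\epsilon,\alpha t-1,k\cdot x-\omega t)\,,\qquad V:=\alpha\,q(\epsilon,\alpha t-1,k\cdot x-\omega t)\,.
$$
Both functions are $\sL$-periodic in $x$, and \eqref{bragg} gives $\im\partial_t\psi+\Delta\psi=V\psi$. The potential is supported in $0\le t\le(\pi+2)/\alpha$. The solution equals $e^{\im\xi\cdot x}$ at the beginning of this interval, and a unimodular multiple of $e^{\im\xi'\cdot x}$ at its end. In between it stays $O(\epsilon)$-close in $L^2$ to the span of these two modes, which gives the lower bound on $\|\psi(t)\|_r$. Moreover
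$$
|V|_{a,b}\lesssim\alpha\big((1+|\omega|)^a+(1+|k|)^b\big)\lesssim\delta',
$$
and for $a=b$ the same bound holds for the norm in $C^b(\R\times\Tor)$.

We place these pulses one after the other. Each of them is smooth and supported in its own time interval, so the norm of their sum is still $O(\delta')$. It remains to take $\delta'$ small and $C_\delta:=(\pi+2)/\delta'$. \hfill$\Box$

\subsection{Proof of Proposition \ref{prop:cheap}}

We first note that
\begin{equation}\label{small}
K_{i+1}=o(N_i)\quad\text{as }\lambda\to\infty\,,\qquad i\ge1\,.
\end{equation}
For $i=1$ this follows from $K_2=N_1^{a/(b-1)}$. If it holds for $i$, then, as $b>2$, we get $K_{i+2}\le K_{i+1}^2=o(K_{i+1}N_i)=o(N_{i+1})$.

We argue by induction on $m$. The segment $[\xi,\xi']$ can be followed, within distance $O(1)$, by $O(|\xi-\xi'|)$ steps of bounded length in $\xi+\Ls_m$. So, after doubling $A$, we may assume that $|\xi-\xi'|\lesssim1$. The energies of $\xi$ and $\xi'$ then differ by $O(N_m)$. If $m=1$, the direct step costs $O(N_1^a)=O(M_1)$.

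If $m\ge2$, we compensate the difference of the energies with the lower coordinates. Starting from $p_m:=\xi'$, we construct $p_{m-1},\dots,p_1$ with $|p_i|^2-|\xi|^2=O(N_i)$. By \eqref{small}, we can move $p_{i+1}$ in the direction $f_i$ by a real amount $O(N_{i+1}/N_i)=O(K_{i+1})$ so as to reach exactly the energy $|\xi|^2$. Let $p_i$ be a point of $p_{i+1}+\Ls_i$ nearest to the point obtained. This rounding changes only the first $i$ coordinates, by $O(1)$, so it changes the energy by $O(N_i)$. All the $p_i$ lie in $\mathcal R_{2A}$, again by \eqref{small}.

We have $p_1-\xi'\in\Ls_{m-1}$ and $|p_1-\xi'|\lesssim K_m$. The step from $\xi$ to $p_1$ costs $O(N_1^a+K_m^b)=O(M_m)$. By the inductive assumption, $p_1$ is joined to $\xi'$ at cost $O(M_{m-1}K_m)=O(M_m)$. \hfill$\Box$

\section{Potentials with the same regularity in time and space}\label{sec:iso}

In this section $L$ is a large integer and $K:=L^4$. A \emph{chain} is a finite path in which every step has length $O(K)$ and changes the energy by $O(K)$. Up to repetitions, these are the $\Gamma$-chains of \cite{BM19} with $\Gamma\asymp K$. When $O(\cdot)$ appears in a hypothesis, the constants in the conclusion depend on it, but never on $L$.

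\begin{proposition}[Long chains]\label{prop:chain}
Let $d\ge57$. For all large $L$ there is a chain of $O(K^{2d+2})$ steps from $0$ to a point $\xi\in\Ls$ with $|\xi|\gtrsim K^{d+1}$.
\end{proposition}

\paragraph{Proof of Theorem \ref{thm:iso}.}
For $a=b$, going along this chain and back to $0$ costs $O(K^{b+2d+2})$. We concatenate these loops for $L=2^n$, $n\ge n_0$, and apply Proposition \ref{prop:follow}. The solution reaches the far end of the $n$-th chain at a time $O(C_\delta K^{b+2d+2})$, and there $\|\psi\|_r\gtrsim K^{(d+1)r}$. \hfill$\Box$

\medskip
The main point in the proof of Proposition \ref{prop:chain} is that a step which changes the energy by $O(K^2)$ can be replaced by a chain, provided the scalar products of the starting point with eight fixed vectors have suitable values (Lemma \ref{lem:split}). These values are lost when the point moves. We therefore use two such systems of vectors, labelled $\rI$ and $\rII$, and each of them serves to restore the other.

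\subsection{A basis of the lattice}

A dilation of $\Ls$ only affects the constants, so we assume that $e:=v_1$ is a unit vector. We shall construct a basis $e,v_2,k_2,\dots,k_{d-1}$ of $\Ls$. We first give names to some of its vectors.
\begin{itemize}
\item The vectors $k_2,k_3$ are the \emph{auxiliary} vectors of system $\rI$, and $k_4,k_5$ are those of system $\rII$.
\item The vectors $k_6,\dots,k_{56}$ form $17$ triples $(g,g',g'')$. We call $g$ a \emph{core}.
\item Each system has eight cores, denoted by $h_1,\dots,h_4,u_1,\dots,u_4$. The remaining core is $g_*$.
\end{itemize}
Let $A$ be a large constant. Let $G=(G_{ij})_{2\le i,j\le d-1}$ be the symmetric matrix with diagonal entries $K^2$, whose other nonzero entries are
$$
AKL^{m-1}\ \text{ for the pair }(h_m,u_m)\text{ of each system},\qquad AK\ \text{ for }(g,g')\,,\qquad KL^2\ \text{ for }(g,g'')\,.
$$

\begin{lemma}\label{lem:basis}
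For $L\ge L_0(A)$ there is a basis $e,v_2,k_2,\dots,k_{d-1}$ of $\Ls$ such that, with constants independent of $A$:
\begin{itemize}
\item[(i)] $k_j=Kf_j+O(AL^3)$ and $k_j\cdot e=O(1)$ for all $j$, and $k_j\cdot v_2=O(L^2)$ for $j\ge6$;
\item[(ii)] $k_i\cdot k_j=G_{ij}+O(K)$, except that the product of an auxiliary vector with a core of the same system is $O(KL^2)$;
\item[(iii)] within each system, $h_m\cdot h_1=O(L^2)$ and $h_m\cdot u_1=O(L^2)$ for $m=2,3,4$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $G=K^2({\rm Id}+O(A/L))$. The Cholesky factorization gives vectors $x_j=Kf_j+O(AL^3)$ in the span of $f_2,\dots,f_j$, with Gram matrix $G$. Here $x_j=Kf_j$ for $j\le5$, and $x_j\perp f_1,\dots,f_5$ for $j\ge6$. We add $L^2f_2$ and $L^2f_3$ to the vectors corresponding to $h_1$ and $u_1$ of system $\rI$, and $L^2f_4$ and $L^2f_5$ to those of system $\rII$. Then we choose $k_j\in v_{j+1}+\Ls_j$ within distance $O(1)$ of $x_j$. This is a triangular change of basis, and (i), (ii) hold.

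To obtain (iii) for system $\rI$, we subtract from $h_m$, $m=2,3,4$, a point of $\Ls_5$ nearest to
$$
L^{-2}(h_m\cdot h_1)f_2+L^{-2}(h_m\cdot u_1)f_3\,.
$$
This vector is $O(L^2)$. The projections of $h_1$ and $u_1$ on the span of $\Ls_5$ are $L^2f_2+O(1)$ and $L^2f_3+O(1)$, so (iii) follows. For system $\rII$ we use $f_4,f_5$. We still have $k_j\in v_{j+1}+\Ls_j$. The projections of the $k_j$, $j\ge6$, on the span of $\Ls_5$ remain $O(L^2)$, so their mutual products change by $O(L^4)=O(K)$. Also, for $2\le l\le5<j$, we have $k_j\cdot f_l=O(1)$ unless $k_j$ is a core of the system of $k_l$. Thus (i), (ii) are preserved.
\end{proof}

We now fix $A$ so large that $h_m\cdot u_m\ge KL^{m-1}$ in each system, and that the $17\times17$ matrix of the products of the cores with the vectors $g'$, which is $AK\,{\rm Id}+O(K)$, has an inverse of norm $O(1/K)$.

\begin{lemma}\label{lem:tune}
Let real numbers $\beta_g=O(K^2L^2)$ be given, one for each core. There is an integer combination $y$ of $e,k_6,\dots,k_{56}$, with coefficients $O(L^2)$, such that
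$$
y\cdot e=O(1)\,,\qquad y\cdot v_2=O(K)\,,\qquad y\cdot g=\beta_g+O(K)\quad\text{for every core }g\,.
$$
If $\beta_g=O(KL^2)$ for all $g$, only $e$ and the vectors $g'$ are needed.
\end{lemma}

\begin{proof}
The matrices of the products of the cores with the vectors $g$, $g''$ and $g'$ are, respectively, $K^2({\rm Id}+o(1))$, $KL^2({\rm Id}+o(1))$ and $AK\,{\rm Id}+O(K)$. We solve the three linear systems in this order, each time rounding the solution to integers. The error goes from $O(K^2L^2)$ to $O(K^2)$, then to $O(KL^2)$, then to $O(K)$, and all the coefficients are $O(L^2)$. We finally add a multiple $O(L^2)$ of $e$ to get $y\cdot e=O(1)$. This changes $y\cdot g$ by $O(L^2)$. The bound on $y\cdot v_2$ follows from Lemma \ref{lem:basis}-(i).
\end{proof}

\subsection{Replacing a step by a chain}

Fix one of the two systems and an integer $\mu=O(L^2)$. Put
$$
\tilde h_1:=h_1+\mu e\,,\qquad\tilde h_m:=h_m\ \ (m\ge2)\,,\qquad\Omega_m:=KL^{m-1},
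$$
so that $\tilde h_m\cdot u_m$ is positive and of order $\Omega_m$.

\begin{definition}
Let $1\le m\le4$. A point $p\in\Ls$ is {\em $m$-tuned} if
$$
|\tilde h_1|^2-2p\cdot e=O(L^2)\,,\qquad p\cdot\tilde h_i=O(\Omega_i)\,,\quad2p\cdot u_i+|u_i|^2=O(\Omega_i)\quad\text{for }i\le m\,.
$$
Every point is $0$-tuned. For $0\le m\le4$, a vector $v\in\Ls$ is {\em $m$-slow} if
$$
|v|=O(K)\,,\qquad v\cdot e=O(L^2)\,,\qquad v\cdot h_i=O(K)\,,\quad v\cdot u_i=O(K)\quad\text{for }1\le i\le m\,.
$$
\end{definition}

The sum of an $m$-tuned point and an $m$-slow vector is $m$-tuned, because $\mu\,v\cdot e=O(K)$.

\begin{lemma}\label{lem:split}
Let $0\le m\le4$, let $p$ be $m$-tuned and let $v$ be $m$-slow. If $E:=|p+v|^2-|p|^2=O(KL^m)$, then $p$ and $p+v$ are joined by a chain of $O(L^m)$ steps.
\end{lemma}

\begin{proof}
For $m=0$ the step itself is a chain. Let $m\ge1$ and write $h:=\tilde h_m$, $u:=u_m$. Exchanging $p$ and $p+v$ if necessary, we assume that $v\cdot h\ge0$. Consider the lattice parabola
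$$
y_n:=nh-n^2e\,,\qquad n\in\Z\,,\quad n=O(L)\,.
$$
For $q=p$ and for $q=p+v$ we have
\begin{align}
|q+y_n|^2&=|q|^2+2n\,q\cdot h+n^2(|h|^2-2q\cdot e)-2n^3h\cdot e+n^4,\label{par1}\\
|q+u+y_n|^2&=|q+y_n|^2+2n\,h\cdot u+O(\Omega_m)\,.\label{par2}
\end{align}
Here $q\cdot h=O(\Omega_m)$ and $h\cdot e=O(L^2)$. The coefficient $|h|^2-2q\cdot e$ is $O(L^2)$ if $m=1$. If $m\ge2$ it is $O(K)$, since $|h_m|^2-|\tilde h_1|^2=O(K)$. Hence both \eqref{par1} and \eqref{par2} change by $O(\Omega_m)$ when $n$ changes by one. Moreover, as $n^2v\cdot e=O(K)$,
$$
|p+v+u+y_n|^2-|p+y_n|^2=E+2n\,h\cdot(u+v)+O(\Omega_m)\,.
$$
Since $0\le h\cdot v\lesssim K$, we have $h\cdot(u+v)\asymp\Omega_m$. So we can choose $n=O(L)$ for which the right hand side is $O(\Omega_m)$. Consider the path
$$
p,\ \ p+y_{\pm1},\ \dots,\ p+y_n,\ \ p+v+u+y_n,\ \dots,\ p+v+u+y_{\pm1},\ \ p+v+u,\ \ p+v\,,
$$
where $\pm$ is the sign of $n$. It has $O(L)$ steps. Each of them changes the energy by $O(KL^{m-1})$, and is $(m-1)$-slow by Lemma \ref{lem:basis}-(i),(ii).

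It remains to check, for $m\ge2$, that the points of this path are $(m-1)$-tuned. For $j=O(L)$ we have $y_j\cdot e=O(L^2)$. By Lemma \ref{lem:basis}-(iii), $y_j\cdot\tilde h_1$ and $y_j\cdot u_1$ are $O(K)$. By (ii), $y_j\cdot h_i$ and $y_j\cdot u_i$ are $O(KL)=O(\Omega_i)$ for $2\le i<m$. The inductive assumption therefore applies to every step.
\end{proof}

\subsection{Conclusion}

We now prove Proposition \ref{prop:chain}. Let $H$ be the hyperplane spanned by $e,k_2,\dots,k_{d-1}$. By Lemma \ref{lem:basis}-(i) these vectors span a parallelepiped of volume $\asymp K^{d-2}$, so the distance of $v_2$ from $H$ is $\kappa\asymp K^{2-d}$. The \emph{layer} $\nu\in\Z$ is the set $\Ls\cap(\nu v_2+H)$. We use the layers with $|\nu|\le\nu_*:=K^{2d-1}$. Note that
\begin{equation}\label{nustar}
\nu_*\kappa\asymp K^{d+1},\qquad\nu_*\kappa^2\asymp K^3.
\end{equation}
Let $C_0$ be a large constant, $\rho_0:=K^2/2+2C_0K$ and $J:=[\rho_0-C_0K,\rho_0+C_0K]$. Given a system $X\in\{\rI,\rII\}$ and $\rho\in J$, we take
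$$
\mu:=\Big\lfloor\sqrt{2\rho-|h_1|^2}\Big\rfloor=O(L^2)\,,\qquad\text{so that}\quad|\tilde h_1|^2-2\rho=O(L^2)\,.
$$
We say that $p$ is an \emph{$(X,\rho,\nu)$-point} if it lies in the layer $\nu$ and, for the system $X$ and this $\mu$,
\begin{equation}\label{point}
p\cdot e=\rho+O(1)\,,\quad p\cdot k_j=O(K^2L^2)\ \ \forall j\,,\quad p\cdot\tilde h_i=O(K)\,,\ \ 2p\cdot u_i+|u_i|^2=O(K)\ \ \forall i\,.
\end{equation}
Such a point is $4$-tuned. Given the first condition, the last two prescribe the products of $p$ with the cores of $X$ up to $O(K)$, and the prescribed values are $O(K^2L^2)$.

By rounding coordinates in the basis $e,k_j$ of $H$, we find in each layer a point $q$ whose orthogonal projection on $H$ is $\rho e+O(K)$, and such that
\begin{equation}\label{ref}
q\cdot e=\rho+O(1)\,,\qquad q\cdot k_j=O(K^2)\quad\forall j\,.
\end{equation}
Adding to $q$ a vector given by Lemma \ref{lem:tune}, we obtain the following fact, with uniform constants:
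\begin{equation}\label{exist}
\text{if }\rho,\rho'\in J\text{ and }|\rho-\rho'|\le1,\text{ some }(\rI,\rho,\nu)\text{-point is also a }(\rII,\rho',\nu)\text{-point.}
\end{equation}
\underline{Moving inside a layer.} We claim that a $(\rI,\rho,\nu)$-point $p$ and a $(\rII,\rho,\nu)$-point $p'$ are joined by a chain of $O(K^2)$ steps.

By \eqref{point} and Lemma \ref{lem:basis}-(i), the coordinates of $p'-p$ in the basis $e,k_j$ are $O(L^2)$. Call \emph{stiff} for $X$ the cores $g$ of $X$, the corresponding vectors $g''$, and the auxiliary vectors of $X$. The other $k_j$, and $e$, are $4$-slow for $X$. No vector is stiff for both systems. Replace the coordinates of $p'$ along the stiff vectors of $\rI$ by those of $p$, and restore the first condition of \eqref{point} by adding a multiple $O(L^2)$ of $e$. The new point differs from $p$ by $O(L^2)$ vectors which are slow for $\rI$, and from $p'$ by $O(L^2)$ vectors which are slow for $\rII$. So its products with the cores of both systems miss the prescribed values by $O(KL^2)$. We correct them by the last statement of Lemma \ref{lem:tune}. This gives a point $p''$ which satisfies \eqref{point} for both systems, such that $p''-p$ involves no stiff vector of $\rI$, and $p''-p'$ no stiff vector of $\rII$.

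The conditions \eqref{point} are convex. Rounding the coordinates along the segment $[p,p'']$, we get a path of $O(L^2)$ steps made of $(\rI,\rho,\nu)$-points, in which each step $v$ is, up to sign, a basis vector that is $4$-slow for $\rI$. Such a step changes the energy by $O(K^2L^2)$. Since $2\rho\asymp K^2$, there is an integer $n=O(L^2)$ such that the step $v+ne$ changes the energy by $O(K^2)$. We replace $v$ by $v+ne$, followed by $|n|$ steps $\pm e$. All these steps are $4$-slow, start from $4$-tuned points, and change the energy by $O(K^2)=O(KL^4)$. Lemma \ref{lem:split} turns the path into a chain of $O(L^2\cdot L^2\cdot L^4)=O(K^2)$ steps. System $\rII$ joins $p''$ to $p'$ in the same way, and the claim follows.

Combining the claim with \eqref{exist} $O(K)$ times, we see that for fixed $\nu$ all the $(X,\rho,\nu)$-points, with $X\in\{\rI,\rII\}$ and $\rho\in J$, are joined by chains of $O(K^3)$ steps.
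\\[1mm]
\underline{Passing to the next layer.} Let $q$ be as in \eqref{ref}, in the layer $\nu$, with $\rho=\rho_0$. By \eqref{nustar}, $q\cdot v_2=\nu\kappa^2+O(K^2)=O(K^3)$. Thus the step $v_2+g_*$ from $q$ changes the energy by $O(K^3)$, with a constant independent of $C_0$ for $L$ large. If $C_0$ is large enough, there is then an integer $|\ell|\le C_0K$ such that
$$
E:=|q+v|^2-|q|^2=O(K^2)\,,\qquad v:=v_2+g_*+\ell e\,.
$$
The point $q+v$ satisfies \eqref{ref} with $\rho=\rho_0+\ell$. Lemma \ref{lem:tune} provides a vector $y$ such that $q+y$ is a $(\rI,\rho_0,\nu)$-point, $q+y+v$ is a $(\rII,\rho_0+\ell,\nu+1)$-point, and $2y\cdot g_*=-E+O(K)$. Then
$$
|q+y+v|^2-|q+y|^2=E+2y\cdot g_*+2y\cdot v_2+2\ell\,y\cdot e=O(K)\,.
$$
So this single step is a chain from the layer $\nu$ to the layer $\nu+1$.
\\[1mm]
\underline{Leaving the origin.} Take a $(\rI,\rho_0,0)$-point $p$. It satisfies $|p|\lesssim K^2$. Let $\mathbf n$ be a unit normal to $H$, and choose a vector $v_i$ of the original basis with $|v_i\cdot\mathbf n|\gtrsim1$. Let $p'$ be a lattice point nearest to $p-\frac{p\cdot v_i}{\mathbf n\cdot v_i}\mathbf n$. Then $|p'|\lesssim K^2$, $p'\cdot v_i=O(1)$, and $p'$ is a $(\rI,\rho_0,\nu)$-point with $|\nu|\lesssim K^d$.

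Follow the segment $[0,p']$, within distance $O(1)$, by $O(K^2)$ lattice steps of bounded length. Let $q,q'$ be the ends of one step, with $|q|\le|q'|$. Their energies differ by $O(K^2)$, and $q\cdot v_i=O(1)$. Since $|q+nv_i|^2=|q|^2+n^2|v_i|^2+O(n)$, there is an integer $0\le n\lesssim K$ with $|q+nv_i|^2=|q'|^2+O(K)$. Then $q,q+v_i,\dots,q+nv_i,q'$ is a chain. Thus $0$ is joined to $p'$ by a chain of $O(K^3)$ steps.

\smallskip
Putting the three parts together, we join $0$ to the layer $\nu_*$ by a chain of $O(\nu_*K^3)=O(K^{2d+2})$ steps. By \eqref{nustar} its endpoint has norm $\gtrsim K^{d+1}$. This proves Proposition \ref{prop:chain}. \hfill$\Box$

\appendix

\section{An exact transfer between two modes}

\begin{lemma}\label{lem:pulse}
There are $\epsilon_0>0$ and smooth functions $z$ (complex) and $q$ (real) of $(\epsilon,s,y)\in[0,\epsilon_0]\times\R^2$, such that $e^{\im y/2}z$ and $q$ are $2\pi$-periodic in $y$,
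\begin{equation}\label{bragg}
\im\epsilon\,\partial_sz+\partial_y^2z+\tfrac14z=\epsilon qz\,,
\end{equation}
and:
\begin{itemize}
\item[(i)] $z=e^{-\im y/2}$ for $s\le-1$, $z=e^{\im y/2}$ for $s\ge\pi+1$, and $q=0$ in both regions;
\item[(ii)] $z(0,s,\cdot)$ is a linear combination of $e^{\pm\im y/2}$ for every $s$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the Mathieu operator $-\partial_y^2+\epsilon\cos y$ on $2\pi$-antiperiodic functions. It preserves parity, and at $\epsilon=0$ the eigenvalue $\frac14$ is simple both on even and on odd functions. By analytic perturbation theory there are real eigenfunctions $\varphi_+$ (even) and $\varphi_-$ (odd), of mean square $\frac12$, with eigenvalues $\frac14+\epsilon\beta_\pm(\epsilon)$, all depending smoothly on small $\epsilon$. At $\epsilon=0$ we have $\varphi_+=\cos\frac y2$, $\varphi_-=\sin\frac y2$ and $\beta_\pm=\pm\frac12$. The function
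$$
Z:=e^{-\im\beta_+s}\varphi_+-\im e^{-\im\beta_-s}\varphi_-
$$
solves \eqref{bragg} with $q=\cos y$, and $|Z|^2$ has mean $1$ in $y$. At $\epsilon=0$,
$$
Z=\cos\tfrac s2\,e^{-\im y/2}-\im\sin\tfrac s2\,e^{\im y/2},\qquad|Z|^2=1+\sin s\,\sin y\,.
$$
We take $z:=Z$ for $0\le s\le\pi$, and switch the potential on and off by means of Madelung's variables.

For $s\in[-1,0]$ and small $\epsilon$, $Z$ does not vanish. So $Z=\sqrt\varrho\,e^{\im\phi}$ with smooth $\varrho,\phi$, and $\int_0^{2\pi}\partial_y\phi\,dy=-\pi$. For any function of this form, the quotient $U:=(\im\epsilon\partial_sZ+\partial_y^2Z+\frac14Z)/Z$ is real if and only if
\begin{equation}\label{cont}
\epsilon\,\partial_s\varrho+2\,\partial_y(\varrho\,\partial_y\phi)=0\,.
\end{equation}
Given a positive periodic $\varrho$ of mean $1$, equation \eqref{cont} has a unique periodic solution $\partial_y\phi$ with integral $-\pi$, and this solution is smooth in all the variables. Let $\chi(s)\in[0,1]$ be smooth, equal to $0$ near $-1$ and to $1$ near $0$. We define $z:=\sqrt{\tilde\varrho}\,e^{\im\tilde\phi}$, where
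$$
\tilde\varrho:=1+\chi(s)(\varrho-1)\,,\qquad\tilde\phi(s,0):=\chi(s)\phi(s,0)\,,
$$
and $\partial_y\tilde\phi$ is the solution of \eqref{cont} associated with $\tilde\varrho$. Then $z=e^{-\im y/2}$ near $s=-1$, and $z=Z$ near $s=0$. The quotient $U$ corresponding to $z$ is real, periodic and smooth.

At $\epsilon=0$ we have $\tilde\varrho(s,\cdot)=\varrho(s',\cdot)$, where $s'\in[-1,0]$ is defined by $\sin s'=\chi(s)\sin s$. By uniqueness in \eqref{cont}, $z(0,s,\cdot)$ is a constant multiple of $Z(0,s',\cdot)$. This gives (ii), and it shows that $U=0$ at $\epsilon=0$. Hence $q:=U/\epsilon$ is smooth. The interval $[\pi,\pi+1]$ is treated in the same way, with $\int_0^{2\pi}\partial_y\phi\,dy=\pi$.
\end{proof}

\end{document}
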